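\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Time-stepping for the supercooled Stefan problem]{A short proof of the convergence of a time-stepping scheme in the supercooled Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free boundary in the supercooled Stefan problem can jump. Kaushansky, Reisinger, Shkolnikov and Song proved that the explicit Euler scheme nevertheless converges to the physical solution globally in time, in the Skorokhod M1 topology, if the initial density is bounded and piecewise monotone on compacts. We give a short, self-contained proof that needs no regularity of the initial law. It rests on a comparison principle, which follows from one integration by parts and the optional stopping theorem, and which treats continuity and discontinuity points alike. The uniqueness of the physical solution, an input to the earlier proofs, comes out as a by-product for arbitrary initial laws.
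\end{abstract}

\maketitle

\section{Introduction}

Given $\alpha>0$ and a probability density $f$ on $[0,\infty)$, the one-phase supercooled Stefan problem on the half-line asks for $u$ and $\Lambda$ such that
\begin{equation}\label{eq:Stefan}
\begin{split}
&\partial_t u=\tfrac12\partial_{xx}u,\quad x>\Lambda_t,\;\;t>0,\\
&u(t,\Lambda_t)=0\quad\text{and}\quad\dot\Lambda_t=\tfrac{\alpha}{2}\,\partial_xu(t,\Lambda_t),\quad t>0,\\
&u(0,\cdot)=f\quad\text{and}\quad\Lambda_0=0.
\end{split}
\end{equation}
Here $-u$ is the temperature of a liquid cooled below its freezing point, and $\Lambda$ is the freezing front. It has been known since the work of \textsc{Sherman} \cite{Sher} that the speed of the front can become infinite in finite time.

\medskip

A probabilistic formulation (see \cite{DIRT,NS,HLS,DNS}) continues the solution past such times. Let $X_{0-}\ge0$ be a random variable, whose law plays the role of $f$, and let $B$ be an independent standard Brownian motion. A \textit{solution} is a non-decreasing right-continuous function $\Lambda$ such that
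\begin{equation}\label{eq:MV}
X_t=X_{0-}+B_t-\Lambda_t,\qquad \Lambda_t=\alpha\pp\Big(\inf_{0\le s\le t}X_s\le0\Big),\qquad t\ge0.
\end{equation}
Throughout, we write
\[
Y_t:=X_{0-}+B_t,\qquad \tau:=\inf\{t\ge0:\,Y_t\le\Lambda_t\},\qquad \Lambda_{0-}:=0.
\]
The paths of $X$ are lower semicontinuous, so \eqref{eq:MV} says that $\Lambda_t=\alpha\pp(\tau\le t)$. This equation does not determine the jumps of $\Lambda$. A solution is called \textit{physical} if
\begin{equation}\label{physical}
\Lambda_t-\Lambda_{t-}=\inf\Big\{x>0:\,\pp\big(\tau\ge t,\,X_{t-}\in(0,x]\big)<\frac{x}{\alpha}\Big\},\quad t\ge0.
\end{equation}

\begin{ass}\label{ass}
$\Lambda$ is a physical solution of \eqref{eq:MV} starting from $X_{0-}\ge0$.
\end{ass}

\noindent This is our only hypothesis. For the existence of physical solutions see \cite[Theorem 6.5]{CRS} and \cite[Theorems 4.1, 4.7]{LS}. We study the following scheme, which goes back to \cite{KR} and is stated in \cite[Definition 1.2]{KRSS}. Its starting value $\Lambda_0=\alpha\pp(X_0\le0)$ can be read off from the law of $X_{0-}$ by \eqref{physical}.

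\begin{dfn}\label{def:scheme}
For $\Delta>0$, put $\Lambda^\Delta_0=\Lambda_0$ and, recursively,
\begin{equation}\label{eq:scheme}
X^\Delta_{n\Delta}=Y_{n\Delta}-\Lambda^\Delta_{n\Delta},\qquad
\Lambda^\Delta_{(n+1)\Delta}=\alpha\pp\Big(\min_{0\le m\le n}X^\Delta_{m\Delta}<0\Big),\qquad n=0,1,\ldots.
\end{equation}
Between grid points, put $\Lambda^\Delta_t=\Lambda^\Delta_{\lfloor t/\Delta\rfloor\Delta}$.
\end{dfn}

Our goal is the following theorem.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{ass}, and let $T\in(0,\infty)$ be a continuity point of $\Lambda$. Then $\Lambda^\Delta|_{[0,T]}\to\Lambda|_{[0,T]}$ as $\Delta\downarrow0$ in the Skorokhod M1 topology on $D([0,T])$.
\end{thm}

This is the main result of \textsc{Kaushansky}, \textsc{Reisinger}, \textsc{Shkolnikov} and \textsc{Song} \cite[Theorem 1.3]{KRSS}, who assume in addition that $X_{0-}$ has a bounded density with finitely many changes of monotonicity on each compact set. Their proof starts from the regularity and uniqueness theory of \cite{DNS}. It derives a local rate of convergence and error propagation bounds, and then carries the convergence across continuity points and across jumps by separate arguments. The local rate \cite[Theorem 1.5]{KRSS} is a further result, which we neither use nor reprove.

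\medskip

A softer route is due to \textsc{Cuchiero}, \textsc{Reisinger} and \textsc{Rigger} \cite[Section 2]{CRR}. They show that an implicit variant of \eqref{eq:scheme} converges along nested meshes to the \textit{minimal} solution of \eqref{eq:MV}, and they note that the explicit scheme behaves in the same way. To reach Theorem \ref{thm:main} from there, one needs two more theorems: that the minimal solution is physical (\cite[Theorem 6.5]{CRS}, \cite[Theorem 4.7]{LS}), and that the physical solution is unique. Uniqueness is proved under various hypotheses in \cite{DNS,MS,Mun,BH}. The shortest argument we know of is that of \textsc{Blore} and \textsc{Hambly} \cite[Section 3]{BH}. It compares Laplace transforms on intervals where the minimal solution is continuous, and it uses the spatial regularity of the density and the physicality of the minimal solution to restart after each jump.

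\medskip

We replace all of these ingredients by one comparison principle.

\begin{dfn}\label{def:super}
A non-decreasing right-continuous function $L:[0,\infty)\to[0,\infty)$ is a \emph{supersolution} if
\begin{equation}\label{eq:super}
\alpha\pp(\sigma\le t)\le L_t,\;\;t\ge0,\qquad\text{where}\quad\sigma:=\inf\{t\ge0:\,Y_t<L_t\}.
\end{equation}
\end{dfn}

\begin{thm}\label{thm:comp}
Suppose Assumption \ref{ass}. Then $\Lambda\le L$ for every supersolution $L$.
\end{thm}

Theorem \ref{thm:main} follows quickly: the scheme stays below $\Lambda$, and its lower limit is a supersolution by Fatou's lemma.

\begin{rmk}\label{rmk:unique}
Every solution is a supersolution, because $\sigma\ge\tau$ when both times refer to the same function. Hence Theorem \ref{thm:comp} shows that a physical solution is the minimal solution. In particular, \textit{there is at most one physical solution, whatever the law of $X_{0-}\ge0$}. This is the uniqueness assertion of \cite[Conjecture 1.3]{HLS}; see also \cite[Section 1.4]{CRS}. To our knowledge it was open in this generality, the obstacle being jumps that accumulate at time $0$ (see the last remark in \cite[Section 3]{BH}).
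\end{rmk}

The idea behind Theorem \ref{thm:comp} is to work with distribution functions instead of densities. One may assume $L\le\Lambda$. Consider
\begin{equation}\label{eq:vw}
v(t,x):=\alpha\pp(Y_{t\wedge\tau}\le x)-x,\qquad w(t,x):=\alpha\pp(Y_{t\wedge\sigma}\le x)-x.
\end{equation}
Between the two fronts $w$ solves the heat equation, and $w\le0$ on both of them. The integral of $w^+$ over $[0,\Lambda_t]$ can therefore grow only by what $\Lambda$ sweeps over in its jumps. By \eqref{physical}, this is at most the amount of $v$ that these jumps leave behind. So $w$ has no larger an integral over $[0,\Lambda_t]$ than $v$. On the other hand, $\sigma\ge\tau$ and Jensen's inequality give the opposite bound, and equality for all $t$ forces $L=\Lambda$.

\medskip

Several of the tools are familiar. Approximation from below is the method of \cite[Section 2]{CRS}, where it is attributed to a preprint version of \cite{DNS}, and of \cite{CRR}. The jump condition \eqref{physical} enters through the same one-sided inequality as in \cite{BH}, and the freezing time $s(x)$ of Section \ref{sec:comp} is the one studied in \cite{Mun}. Our integration by parts is the usual proof of Kato's inequality \cite{Kato} and of $L^1$-contraction. The potentials $\E[(a-Y_{t\wedge\sigma})^+]$ are standard in Skorokhod embedding (see \cite{Obl}), and optional stopping is applied to \eqref{eq:MV} in \cite[Theorem 1.1]{HLS}. What we believe to be new is the estimate of $w^+$ between the two fronts, which needs no information about the jumps of $L$.

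\medskip

Section \ref{sec:prelim} collects elementary properties of $v$ and $w$ and recalls the criterion for M1 convergence. Theorem \ref{thm:comp} is proved in Section \ref{sec:comp}, and Theorem \ref{thm:main} in Section \ref{sec:main}. Besides that criterion, we use only textbook facts about Brownian motion: the strong Markov property, optional stopping and the Cameron--Martin theorem.

\section{Preliminaries}\label{sec:prelim}

In Subsections \ref{subsec:fronts} and \ref{subsec:heat} we suppose Assumption \ref{ass}, fix a supersolution $L\le\Lambda$, and define $\sigma$, $v$, $w$ by \eqref{eq:super} and \eqref{eq:vw}. Then $\tau\le\sigma$ are stopping times of the right-continuous filtration generated by $Y$. By their definitions and right-continuity,
\begin{equation}\label{eq:paths}
\begin{aligned}
&Y_t>\Lambda_t\;\text{ on }\{\tau>t\},&\qquad &Y_\tau\le\Lambda_\tau\;\text{ on }\{\tau<\infty\},\\
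&Y_t\ge L_t\;\text{ on }\{\sigma>t\},&&Y_\sigma\le L_\sigma\;\text{ on }\{\sigma<\infty\}.
\end{aligned}
\end{equation}
Since $Y$ is continuous and $Y_0\ge0$, the stopped processes $Y_{\cdot\wedge\tau}$ and $Y_{\cdot\wedge\sigma}$ are non-negative.

\subsection{Values on the two fronts}\label{subsec:fronts}

Part (b) of the next lemma is the only step in the proof of Theorem \ref{thm:comp} that uses \eqref{physical}.

\begin{lem}\label{lem:fronts}
\begin{enumerate}[(a)]
\item For $t>0$, we have $w(t,L_t)\le0$ and $w(t,\Lambda_t)\le0$.
\item For $0\le t\le T$ and $\Lambda_{t-}\le x\le\Lambda_t$, we have $w(t,x)^+\le v(T,x)$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof.} Let $t\ge0$. If $Y_{t\wedge\tau}>x\ge\Lambda_{t-}$, then $\tau\ge t$ by \eqref{eq:paths}, so $\sigma\ge t$ and $Y_{t\wedge\sigma}=Y_t>x$. Moreover, $\{Y_{t\wedge\tau}\le\Lambda_t\}=\{\tau\le t\}$. Thus
\begin{equation}\label{eq:order}
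w(t,x)\le v(t,x)\;\text{ for }x\ge\Lambda_{t-},\qquad\text{and}\qquad v(t,\Lambda_t)=0.
\end{equation}

\smallskip

\noindent\textbf{(a).} The second inequality follows from \eqref{eq:order}. The first follows from \eqref{eq:super}, because $\{Y_{t\wedge\sigma}\le L_t\}\subset\{\sigma\le t\}\cup\{Y_t=L_t\}$ and $Y_t$ has no atoms for $t>0$.

\smallskip

\noindent\textbf{(b).} By \eqref{eq:order}, it suffices to show $0\le v(t,x)\le v(T,x)$. The event $\{Y_{t\wedge\tau}\le x\}$ is contained in $\{\tau\le t\}$, on which $Y_{T\wedge\tau}=Y_{t\wedge\tau}$. This gives $v(t,x)\le v(T,x)$. We know that $v(t,\Lambda_t)=0$, and for $\Lambda_{t-}\le x<\Lambda_t$ the condition \eqref{physical} yields
\[
\alpha\pp(Y_{t\wedge\tau}\le x)\ge\alpha\pp(\tau<t)+\alpha\pp(\tau\ge t,\,\Lambda_{t-}<Y_t\le x)\ge\Lambda_{t-}+(x-\Lambda_{t-})=x.
\]
Hence $v(t,x)\ge0$. \qed

\subsection{The heat equation}\label{subsec:heat}

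The function $w$ solves the heat equation to the right of $L$ and is frozen to the left of it. Let $U:=\{(t,x):\,t>0,\,x>L_t\}$. As $L$ is non-decreasing and right-continuous, $U$ is the union of the open rectangles $(0,t_1)\times(L_{t_1}+\eta,\infty)$ with $t_1,\eta>0$.

\begin{lem}\label{lem:heat}
\begin{enumerate}[(a)]
\item On $U$, the function $w$ is smooth and $\partial_tw=\frac12\partial_{xx}w$. Moreover, $\partial_tw$ is integrable on every bounded Borel subset of $U$.
\item For all but countably many $x$, the function $w(\cdot,x)$ is continuous on $[0,\infty)$ and constant on $\{t:\,L_t\ge x\}$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof. (a).} For $(t,x)\in U$, we have $Y_\sigma\le L_t<x$ on $\{\sigma\le t\}$. Therefore
\[
\pp(Y_{t\wedge\sigma}\le x)=\pp(Y_t\le x)+\pp(\sigma\le t,\,Y_t>x)=:g(t,x)+h(t,x).
\]
Let $\Phi$ be the standard Gaussian distribution function. Then $g(t,x)=\E[\Phi((x-Y_0)/\sqrt t)]$ is a smooth solution of the heat equation for $t>0$, and $\int_\rr|\partial_tg(t,x)|\dd x\le(2\pi t)^{-1/2}$, which is integrable at $t=0$. By the strong Markov property,
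\[
h(t,x)=\E\big[k(t-\sigma,x-Y_\sigma)\,\one_{\{\sigma\le t\}}\big],\qquad
k(r,y):=\begin{cases}\Phi(-y/\sqrt r),&r>0,\\ 0,&r\le0.\end{cases}
\]
On $\rr\times[\eta,\infty)$, for any $\eta>0$, the function $k$ is smooth with bounded derivatives, and $\partial_rk=\frac12\partial_{yy}k\ge0$. For $(t,x)\in(0,t_1)\times(L_{t_1}+\eta,\infty)$ we may replace $\{\sigma\le t\}$ by the fixed event $\{\sigma\le t_1\}$, on which $x-Y_\sigma>\eta$, and differentiate under the expectation. So $h$ is smooth on $U$ and $\partial_th=\frac12\partial_{xx}h\ge0$. Finally, $0\le h\le1$, so for each $x$ the integral of $\partial_th$ over the interval $\{t:\,(t,x)\in U\}$ is at most $1$. The claims follow for $w=\alpha(g+h)-x$.

\smallskip

\noindent\textbf{(b).} All but countably many $x$ satisfy $\pp(Y_0=x)=\pp(\sigma<\infty,\,Y_\sigma=x)=0$. For such $x$ we have $\pp(Y_{t\wedge\sigma}=x)=0$ for every $t\ge0$, so $w(\cdot,x)$ is continuous by dominated convergence. Now let $L_t\ge x$ and $r>t$. On $\{\sigma\le t\}$, the variables $Y_{r\wedge\sigma}$ and $Y_{t\wedge\sigma}$ agree. On $\{\sigma>t\}$, both are at least $L_t$ by \eqref{eq:paths} and continuity, so both exceed $x$ almost surely. Thus $w(r,x)=w(t,x)$. \qed

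\subsection{M1 convergence}\label{subsec:M1}

We need one fact about the M1 topology on the space $D([0,T])$ of right-continuous functions with left limits \cite[Corollary 12.5.1]{Whi}. Non-decreasing functions in $D([0,T])$ converge in M1 to an element of $D([0,T])$ if and only if they converge to it pointwise on a dense subset of $[0,T]$ containing $0$ and $T$. In \cite{KRSS} this criterion serves as the definition.

\section{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

Lowering $L$ delays $\sigma$, so the minimum of two supersolutions is a supersolution. Since $\Lambda$ is a supersolution, we may replace $L$ by $L\wedge\Lambda$. We thus assume $L\le\Lambda$, as in Section \ref{sec:prelim}.

Fix $T>0$ and put $a:=\Lambda_T$. For $0<x<a$, the freezing time $s(x):=\inf\{t\ge0:\,\Lambda_t>x\}$ satisfies
\begin{equation}\label{eq:s}
s(x)\le T\qquad\text{and}\qquad\Lambda_{s(x)-}\le x\le\Lambda_{s(x)}.
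\end{equation}
The next proposition says that no positive mass of $w$ is created between the fronts.

\begin{prop}\label{prop:mass}
We have $\displaystyle\int_0^a w(T,x)^+\dd x\le\int_0^a w(s(x),x)^+\dd x$.
\end{prop}

\noindent\textbf{Proof.} Given $\epsilon>0$, choose a smooth convex $\beta:\rr\to\rr$ that vanishes on $(-\infty,\epsilon]$ and satisfies $0\le\beta'\le1$ and $|\beta(y)-y^+|\le2\epsilon$ for all $y$. By Lemma \ref{lem:heat}(a), the function $\partial_t[\beta(w)]=\beta'(w)\,\partial_tw$ is integrable over
\[
V:=\{(t,x):\,0<t<T,\;L_t<x<\Lambda_t\}\subset U.
\]
We compute its integral $I$ over $V$ in both orders.

\smallskip

First fix $t\in(0,T)$ with $L_t<\Lambda_t$. The function $w(t,\cdot)$ is right-continuous at $L_t$ by \eqref{eq:vw}, smooth on $(L_t,\infty)$, and non-positive at $L_t$ and at $\Lambda_t$ by Lemma \ref{lem:fronts}(a). So $\beta'(w(t,\cdot))$ vanishes near both ends of $(L_t,\Lambda_t)$, and
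\[
\int_{L_t}^{\Lambda_t}\beta'(w)\,\partial_tw\dd x=\frac12\int_{L_t}^{\Lambda_t}\beta'(w)\,\partial_{xx}w\dd x=-\frac12\int_{L_t}^{\Lambda_t}\beta''(w)\,(\partial_xw)^2\dd x\le0.
\]
Hence $I\le0$.

\smallskip

Next fix $x\in(0,a)$ outside the exceptional set of Lemma \ref{lem:heat}(b). Up to endpoints, $\{t:\,(t,x)\in V\}$ is the initial segment of $[s(x),T]$ on which $L_t<x$. The function $w(\cdot,x)$ is continuous on $[s(x),T]$, smooth inside this (possibly empty) segment, and constant after it. Integrating in $t$ first, we therefore get
\[
I=\int_0^a\Big(\beta\big(w(T,x)\big)-\beta\big(w(s(x),x)\big)\Big)\dd x.
\]
The proposition follows from $I\le0$ by letting $\epsilon\downarrow0$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:comp}.} Proposition \ref{prop:mass}, \eqref{eq:s} and Lemma \ref{lem:fronts}(b) give
\[
\int_0^a w(T,x)\dd x\le\int_0^a w(s(x),x)^+\dd x\le\int_0^a v(T,x)\dd x.
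\]
Since $\int_0^a\pp(Z\le x)\dd x=\E[(a-Z)^+]$ for any random variable $Z\ge0$, this means that
\begin{equation}\label{eq:potential}
\E\big[(a-Y_{T\wedge\sigma})^+\big]\le\E\big[(a-Y_{T\wedge\tau})^+\big].
\end{equation}
By \eqref{eq:paths}, a path stopped at $\tau\le T$ or at $\sigma\le T$ is stopped at or below $a$. Together with $(y-a)^+=(a-y)^++y-a$, this shows that
\[
\begin{split}
(Y_T-a)^+\,\one_{\{\tau\le T<\sigma\}}&=(Y_{T\wedge\sigma}-a)^+-(Y_{T\wedge\tau}-a)^+\\
&=(a-Y_{T\wedge\sigma})^+-(a-Y_{T\wedge\tau})^++B_{T\wedge\sigma}-B_{T\wedge\tau}.
\end{split}
\]
The last line has non-positive expectation, by \eqref{eq:potential} and optional stopping. Consequently,
\begin{equation}\label{eq:null}
\pp(\tau\le T<\sigma,\;Y_T>a)=0.
\end{equation}

\smallskip

It remains to remove the condition $Y_T>a$. Fix $t\in[0,T)$, and let $\gamma$ be the continuous function that equals $0$ on $[0,t]$, equals $a+1$ on $[T,\infty)$, and is affine in between. View $\tau$ and $\sigma$ as functionals of the path. If $\tau(Y)\le t$ and $\sigma(Y)>T$, then $\tau(Y+\gamma)\le t$, $\sigma(Y+\gamma)>T$ and $Y_T+\gamma_T>a$. That is, the path $Y+\gamma$ lies in the null set of \eqref{eq:null}. By the Cameron--Martin theorem, the law of $Y+\gamma$ is absolutely continuous with respect to that of $Y$. So $\pp(\tau\le t,\,\sigma>T)=0$, and
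\[
\Lambda_t=\alpha\pp(\tau\le t)\le\alpha\pp(\sigma\le T)\le L_T.
\]
This holds whenever $0\le t<T$. Letting $T\downarrow t$ gives $\Lambda_t\le L_t$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first note that $\Lambda^\Delta$ is non-decreasing. From time $\Delta$ on, this is clear from \eqref{eq:scheme}. For the first step, \eqref{physical} at $t=0$ gives $\alpha\pp(X_{0-}\le x)\ge x$ for $0<x<\Lambda_0$, and so $\Lambda^\Delta_\Delta=\alpha\pp(X_{0-}<\Lambda_0)\ge\Lambda_0=\Lambda^\Delta_0$. Therefore the functions
\[
\ell_t:=\liminf_{\Delta\downarrow0}\Lambda^\Delta_t\qquad\text{and}\qquad L_t:=\inf_{r>t}\ell_r,\qquad t\ge0,
\]
are non-negative and non-decreasing, and $L$ is right-continuous.

\begin{lem}\label{lem:scheme}
\begin{enumerate}[(a)]
\item $\Lambda^\Delta\le\Lambda$ for every $\Delta>0$.
\item $L$ is a supersolution.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof. (a).} We have $\Lambda^\Delta_0=\Lambda_0$. If $\Lambda^\Delta_{m\Delta}\le\Lambda_{m\Delta}$ for all $m\le n$, then $X^\Delta_{m\Delta}\ge X_{m\Delta}$ for these $m$, so $\Lambda^\Delta_{(n+1)\Delta}\le\alpha\pp(\tau\le n\Delta)\le\Lambda_{(n+1)\Delta}$. This proves the claim at grid points, and the monotonicity of $\Lambda$ extends it to all times.

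\smallskip

\noindent\textbf{(b).} Define $\sigma$ as in \eqref{eq:super}, fix $t>0$, and consider a path with $\sigma<t$. Then $Y_r<L_r$ for some $r<t$. By continuity, there are $r<r_1<r_2<t$ with
\[
\max_{[r_1,r_2]}Y<L_r\le\ell_{r_1}.
\]
For all small $\Delta$, we thus have $\max_{[r_1,r_2]}Y<\Lambda^\Delta_{r_1}$, and $[r_1,r_2]$ contains a grid point $m\Delta$ with $(m+1)\Delta\le t$. At this grid point $X^\Delta_{m\Delta}<0$. Fatou's lemma now gives
\[
\alpha\pp(\sigma<t)\le\liminf_{\Delta\downarrow0}\,\alpha\pp\Big(\min_{0\le m\le\lfloor t/\Delta\rfloor-1}X^\Delta_{m\Delta}<0\Big)=\ell_t.
\]
Taking right limits in $t$ yields \eqref{eq:super}. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}.} By Lemma \ref{lem:scheme}(b) and Theorem \ref{thm:comp}, we have $\Lambda_r\le L_r\le\ell_t$ for $0\le r<t$. Letting $r\uparrow t$ and using Lemma \ref{lem:scheme}(a), we obtain
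\[
\Lambda_{t-}\le\liminf_{\Delta\downarrow0}\Lambda^\Delta_t\le\limsup_{\Delta\downarrow0}\Lambda^\Delta_t\le\Lambda_t,\qquad t>0.
\]
Hence $\Lambda^\Delta_t\to\Lambda_t$ at every continuity point $t>0$ of $\Lambda$, and also at $t=0$, where $\Lambda^\Delta_0=\Lambda_0$. These times are dense and include $0$ and $T$. The criterion of Subsection \ref{subsec:M1}, applied along an arbitrary sequence $\Delta\downarrow0$, completes the proof. \qed

\end{document}
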